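\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\fA}{\mathfrak A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\begin{document}
\title{Observable sets for the Schr\"odinger equation on the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the measurable subsets $\omega$ of the disk from which the Dirichlet Schr\"odinger equation is observable. For any bounded time-independent potential and any set of times of positive measure, observability holds if and only if $\omega$ fills a fixed proportion of every boundary layer $\{1-\eps<|z|<1\}$. For time-dependent potentials, on a time interval, the criterion is the same together with unique continuation. The latter cannot be omitted: we construct a smooth real potential and a nonzero solution which vanishes on almost half of the disk. We also show that the time-averaged position densities of solutions are bounded in $L^q$, locally in the open disk, exactly for $q<2$.
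\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\D$ be the open unit disk, with points $z=re^{i\theta}$, and let $H_0=-\Delta$ with the Dirichlet condition. Fix $T>0$ and a bounded real potential $V$. We write $u(t)=U_V(t)u^0$ for the solution of
\begin{equation}\label{e:S}
i\partial_tu=\big(H_0+V(t,z)\big)u,\qquad u(0)=u^0\in L^2(\D).
\end{equation}
Given measurable sets $\cT\subset(0,T)$ and $\omega\subset\D$, the equation is \emph{observable} from $\cT\times\omega$ if, for some $C$,
\begin{equation}\label{e:obs}
\|u^0\|_{L^2(\D)}^2\le C\int_\cT\|U_V(t)u^0\|_{L^2(\omega)}^2\,dt\qquad\text{for all }u^0\in L^2(\D).
\end{equation}
By duality this amounts to exact controllability from $\cT\times\omega$. It implies the unique continuation property
\begin{equation}\label{UCP}\tag{UCP}
U_V(t)u^0=0\ \text{ a.e. on }\cT\times\omega\quad\Longrightarrow\quad u^0=0 .
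\end{equation}

Anantharaman, L\'eautaud and Maci\`a \cite{ALM} deduced \eqref{e:obs} from their structure theorem for Wigner measures, under the following assumptions: $\cT=(0,T)$, the set $\omega$ contains all points of $\D$ near some point of $\partial\D$, the potential is smooth, and either it is independent of $t$ or \eqref{UCP} holds. They showed that \eqref{e:obs} fails if $\omega\Subset\D$. They also proved that weak limits of the densities $|u|^2$ are absolutely continuous in the open disk. This leaves three questions. Which sets exactly are observable? Is the hypothesis \eqref{UCP} needed? How integrable are the limit densities?

\subsection{Main results}
Put $A_\eps=\{1-\eps<|z|<1\}$. We say that a measurable set $\omega\subset\D$ is \emph{thick at the boundary} if
\[
\liminf_{\eps\to0}\eps^{-1}|\omega\cap A_\eps|>0,\qquad\text{equivalently}\qquad\delta(\omega):=\inf_{0<\eps\le1}\eps^{-1}|\omega\cap A_\eps|>0 .
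\]

\begin{theorem}\label{t:static}
Let $V\in L^\infty(\D;\R)$ be independent of $t$, let $\cT$ have positive measure, and let $\omega\subset\D$ be measurable. Then \eqref{e:obs} holds if and only if $\omega$ is thick at the boundary.
\end{theorem}

For example, $\{re^{i\theta}:r_0<r<1,\ \theta\in\Gamma\}$ is observable for every $\Gamma$ of positive measure, even a nowhere dense one. So is the union of the annuli $4^{-j}<1-r<2\cdot4^{-j}$. An inscribed polygon is not observable, nor is a smaller disk tangent to $\partial\D$.

\begin{theorem}\label{t:dynamic}
Let $V\in C([0,T];L^\infty(\D;\R))$, let $\cT=(0,T)$, and let $\omega\subset\D$ be measurable. Then \eqref{e:obs} holds if and only if $\omega$ is thick at the boundary and \eqref{UCP} holds.
\end{theorem}

One would like to remove \eqref{UCP} from this statement. This is impossible, already for the potentials and the sets considered in \cite{ALM}.

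\begin{theorem}\label{t:counter}
For every $T>0$ and $c\in(0,1)$ there are a real potential $V\in C^\infty([0,T]\times\overline\D)$ and a nonzero solution $u\in C^\infty([0,T]\times\overline\D)$ of \eqref{e:S} which vanishes on $[0,T]\times\{\operatorname{Re}z>c\}$.
\end{theorem}

The Neumann trace of this solution vanishes on an arc, so the unique continuation hypothesis is also necessary in the boundary observability result \cite[Theorem~1.3]{ALM}. No such example exists for $c<0$, by the Carleman estimate of \cite{BP}.

The last theorem is used in the proof of the first two.

\begin{theorem}\label{t:Lp}
Let $2\le p<4$. If $f$ is a sum of eigenfunctions of $H_0$ whose eigenvalues lie in an interval of length $1$, then
\begin{equation}\label{e:Zyg}
\big\|(1-|z|)^{\frac12-\frac1p}f\big\|_{L^p(\D)}\le C_p\|f\|_{L^2(\D)} .
\end{equation}
Every solution of $i\partial_tu-H_0u=F$ satisfies
\begin{equation}\label{e:LpL2}
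\big\|(1-|z|)^{\frac12-\frac1p}u\big\|_{L^p(\D;L^2(0,T))}\le C_{p,T}\big(\|u(0)\|_{L^2(\D)}+\|F\|_{L^1(0,T;L^2(\D))}\big).
\end{equation}
\end{theorem}

Taking $F=Vu$ and $p=2q$, we obtain the following.

\begin{corollary}\label{c:reg}
Let $V\in L^\infty((0,T)\times\D;\R)$ and let $(u_j^0)$ be bounded in $L^2(\D)$. In the open disk, any weak-$*$ limit of the measures $\big(\int_0^T|U_V(t)u^0_j|^2dt\big)dz$ has a density $\rho$, and $(1-|z|)^{1-1/q}\rho\in L^q(\D)$ for all $1\le q<2$.
\end{corollary}

\subsection{Stationary solutions}
Among the weak limits of squared eigenfunctions of $H_0$ are the probability measures
\begin{equation}\label{e:sigma}
d\sigma_\alpha=\frac{\one_{\{|\cos\alpha|<r<1\}}\,dz}{2\pi\sin\alpha\,\sqrt{r^2-\cos^2\alpha}},\qquad 0<\alpha<\pi;
\end{equation}
see \cite[Section~1.3]{ALM}. Their densities are not in $L^2_{\rm loc}(\D)$. Hence Theorem~\ref{t:Lp} fails for $p=4$ and Corollary~\ref{c:reg} fails for $q=2$, even locally. As $\alpha\to0$ these measures concentrate in thinner and thinner layers $A_\eps$. By H\"older's inequality, the power of $1-|z|$ in Theorem~\ref{t:Lp} therefore cannot be lowered.

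\subsection{The method}
For Theorems~\ref{t:static} and~\ref{t:dynamic} we separate the eigenfunctions according to the angle at which their rays meet the boundary.

When this angle is bounded below, Theorem~\ref{t:Lp} allows us to approximate $V$ and $\one_\omega$ by smooth functions. At high frequency the problem then splits into Schr\"odinger equations on the circle, attached to the families of periodic orbits.

When the angle is small (the \emph{glancing} regime) no approximation is possible, because $\omega$ may look different in each layer $A_\eps$. We need a bound that depends only on the measure of $\omega$ in a layer, and we must keep different layers from interfering. The first point uses rotation invariance and the connectedness of the circle. The second uses a Hardy space in the angular variable.

\subsection{Relations to other works}
\subsubsection{Regularity of limit measures}
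On the two-dimensional torus, eigenfunctions are bounded in $L^4$ \cite{Zyg}, and the analogue of \eqref{e:LpL2} is due to Bourgain, Burq and Zworski \cite{BBZ}. Our proof adapts Zygmund's convexity argument to the presence of caustics. Spectral projectors on the disk over shrinking intervals are studied in $L^\infty$ by Chabert and Colin de Verdi\`ere \cite{CC}, and in $L^4$ by Chabert \cite{Cha}, who also points out that Zygmund's $L^4$ bound fails there.

\subsubsection{Observability}
On the two-dimensional torus, rough potentials are treated in \cite{BBZ} and measurable sets by Burq and Zworski \cite{BZ19}. The use of a Zygmund inequality to approximate rough data comes from these papers. Burq and Zhu \cite{BZh1,BZh2} allow measurable sets of times in several geometries. In \cite{BZh2} they single out the disk as a case left open, and expect a positive answer; Theorem~\ref{t:static} confirms this. On the disk, it is remarked in \cite{ALM} that $V$ may be taken continuous outside a null set. Filippas, Laurent and L\'eautaud \cite{FLL} proved \eqref{UCP} for open sets when $V$ is Gevrey~2 in time.

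The reduction to equations on the circle is the central idea of \cite{ALM}. We give an independent proof, valid for rough data, by the method of limit operators \cite{RRS}. The use of translations in Lemma~\ref{l:layer} is inspired by Nazarov's work on lacunary series \cite{Naz}. Lemma~\ref{l:window} is a variant of the frequency criteria of \cite{BZ04,RTTT}.

\subsubsection{Failure of unique continuation}
Local counterexamples with smooth \emph{complex} potentials are due to Lascar and Zuily \cite{LZ}. In Theorem~\ref{t:counter} the potential must be real, and the solution must be global and satisfy the boundary condition. For the wave equation, a real counterexample on a suitable planar domain was recently obtained by Liao, L\"u and Zhang \cite{LLZ}. Our construction removes errors by adding faster and faster oscillations, in the manner of Nash \cite{Nash}.

\begin{remark}
We do not treat observation of the Neumann trace from measurable subsets of $\partial\D$, space-time sets which are not products, or observability for potentials which are merely in $L^\infty((0,T)\times\D)$.
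\end{remark}

\subsection{Plan of the proofs}
Section~\ref{s:modes} describes the eigenfunctions in a spectral window, and Section~\ref{s:Lp} proves Theorem~\ref{t:Lp}. The two regimes are studied in Sections~\ref{s:glancing} and~\ref{s:structure} and combined in Section~\ref{s:obs}. Section~\ref{s:counter} proves Theorem~\ref{t:counter} and can be read on its own. Appendix~\ref{s:bessel} derives the Bessel asymptotics. We write $\lesssim$ and $\asymp$ for inequalities up to constants independent of the frequencies and scales involved, and $\|\cdot\|$ for Hilbert space norms and operator norms.

\section{Eigenfunctions in a spectral window}\label{s:modes}

\subsection{Modes}
Let $j_{n,k}$ be the $k$-th positive zero of $J_n$. A \emph{mode} is a pair $a=(n_a,\lambda_a)$ with $n_a\in\Z$ and $\lambda_a=j_{|n_a|,k_a}$. We call $k_a\ge1$ its \emph{rank} and $E_a=\lambda_a^2$ its \emph{energy}, and we set $\beta_a=(1-n_a^2/\lambda_a^2)^{1/2}$. Glancing modes are those with small $\beta_a$. For $|\nu|<x$ let
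\[
w=w(\nu,x)=\sqrt{x^2-\nu^2},\qquad S=S(\nu,x)=w-\nu\arccos(\nu/x).
\]
Then
\begin{equation}\label{e:dS}
\partial_xS=\frac wx,\qquad\partial_\nu S=-\arccos\frac\nu x,\qquad\partial_\nu^2S=\frac1w,\qquad S\asymp\frac{w^3}{x^2}\ \text{ if }\nu\ge0 .
\end{equation}
The following classical facts are justified in Appendix~\ref{s:bessel}.

\begin{lemma}\label{l:bessel}
Let $n\ge0$ be an integer.
\begin{itemize}
\item[(i)] For $x>0$, $|J_n(x)|\lesssim\big((1+x)^{1/3}+(n-x)_+\big)^{-1}$ and $|J_n'(x)|\le1$.
\item[(ii)] For $x>n$, $J_n(x)=\sqrt{2/(\pi w)}\,\varrho_n\sin\phi_n$, where $\phi_n(j_{n,k})=k\pi$. On $\{S\ge c\}$, with constants depending only on $c>0$, we have $\varrho_n\asymp1$, $\varrho_n=1+O(S^{-1})$, $d\phi_n/dS\asymp1$ and
\[
\phi_n=S+\frac\pi4-\frac1{8w}-\frac{5n^2}{24w^3}+O(S^{-2})=S+\frac\pi4+O(S^{-1}).
\]
\item[(iii)] Every mode satisfies $\lambda_a\beta_a^3\asymp k_a$. The functions
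\[
\psi_a=\varrho_{|n_a|}(\lambda_a)^{-1}\sqrt{\lambda_a/(2\beta_a)}\;J_{n_a}(\lambda_ar)e^{in_a\theta}
\]
form an orthonormal basis of $L^2(\D)$, and $H_0\psi_a=E_a\psi_a$.
\item[(iv)] $j_{n,k+1}-j_{n,k}\gtrsim1$, and $j_{n',k}^2-j_{n,k}^2\ge n'^2-n^2$ for $n'>n$.
\end{itemize}
\end{lemma}

Let $\eps_a=\frac12(1-|n_a|/\lambda_a)\asymp\beta_a^2$. On $A_{\eps_a}$ we have $|\psi_a|\asymp|\sin\phi|/\beta_a$, where $\phi=\phi_{|n_a|}(\lambda_ar)$ and $d\phi/dr\asymp\lambda_a\beta_a\gtrsim\beta_a^{-2}$. The part of $A_{\eps_a}$ where $|\sin\phi|\le\eta$ thus has area $O(\eta\beta_a^2)$. Consequently
\begin{equation}\label{e:diag}
\big(|F|/\beta_a^2\big)^3\lesssim\int_F|\psi_a|^2dz\lesssim|F|/\beta_a^2\qquad\text{for measurable }F\subset A_{\eps_a}.
\end{equation}

\subsection{Blocks}
Let $\lambda\ge\lambda_0$, where $\lambda_0$ is a large absolute constant, and let $0<\beta\le1$. The \emph{block} $\cB=\cB(\lambda,\beta)$ is the set of modes with
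\[
n_a\ge0,\qquad\beta^2\le1-n_a/\lambda\le4\beta^2,\qquad\lambda^2-1/\beta\le E_a\le\lambda^2 .
\]
Only nonempty blocks are considered. For $a\in\cB$ we have $\beta_a^2\le8\beta^2$, so Lemma~\ref{l:bessel}(iii) gives
\begin{equation}\label{e:K}
K:=\lambda\beta^3\gtrsim k_a\ge1,\qquad\text{and}\qquad0\le\lambda-\lambda_a\le(\lambda\beta)^{-1}.
\end{equation}
It follows that $\beta_a\asymp\beta$ and $\eps_a\ge\beta^2/4$. By Lemma~\ref{l:bessel}(iv), $n_a$ determines $a\in\cB$. We therefore view $\cB$ as a set of integers, and write $\lambda_n,k_n,\psi_n$ for $n\in\cB$. For $\ell\ge1$ let $\cB_\ell=\{n\in\cB:n+\ell\in\cB\}$.

\begin{lemma}\label{l:count}
A block has $O(K)$ elements. Any interval of length $\lambda\beta/\ell$ contains $O(1)$ elements of $\cB_\ell$.
\end{lemma}

\begin{proof}
If $\beta\le1/4$, then $n\ge3\lambda/4>1/\beta$ on $\cB$, so the ranks $k_n$ are distinct by Lemma~\ref{l:bessel}(iv). With \eqref{e:K} this gives the first assertion, which is trivial for $\beta>1/4$. For the second we may now assume that $K$ is large.

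On the convex hull of $\cB$ we have $w(\nu,\lambda)\asymp\lambda\beta$ and $|\partial_\nu S(\nu,\lambda)|\lesssim\beta$. Lemma~\ref{l:bessel}(ii) and \eqref{e:K} give
\[
S(n,\lambda)=(k_n-\tfrac14)\pi+O(1/K),\qquad n\in\cB .
\]
Hence distinct elements of $\cB$ are at distance $\gtrsim1/\beta$ (again trivially if $\beta>1/4$). In particular $\ell\gtrsim1/\beta$ if $\cB_\ell\ne\emptyset$.

The function $\Phi(\nu)=S(\nu+\ell,\lambda)-S(\nu,\lambda)$ satisfies $\Phi'\asymp\ell/(\lambda\beta)$ on the convex hull of $\cB_\ell$, and $\dist(\Phi(n),\pi\Z)\lesssim1/K$ on $\cB_\ell$. On an interval of length $\lambda\beta/\ell$ it varies by $O(1)$. The elements of $\cB_\ell$ in this interval thus lie in $O(1)$ intervals of length $O(\lambda\beta/(\ell K))=O(1/\beta)$, and each of these contains $O(1)$ of them.
\end{proof}

\begin{lemma}\label{l:orth}
Fix $\chi\in C_c^\infty(0,\infty)$ and let $0<W\lesssim\lambda\beta$. Write $w_n=w(n,x)$, and put $g_n(x)=\chi(w_n/W)w_n^{-1/2}e^{iS(n,x)}$ for $x>n$ and $g_n(x)=0$ for $x\le n$. For every $\ell\ge1$, the Gram matrices in $L^2(\R_+,x\,dx)$ of the families $(g_{n+\ell}\overline{g_n})_{n\in\cB_\ell}$ and $(g_{n+\ell}g_n)_{n\in\cB_\ell}$ have norm $O(1)$.
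\end{lemma}

\begin{proof}
Use the variable $\rho=x^2$. The entry of index $(n,n')$ has the form $\int be^{i\Psi}d\rho$, where $|\partial_\rho^kb|\lesssim W^{-2-2k}$. The amplitude $b$ is supported in an interval of length $O(W^2)$, on which $w(\nu,x)\asymp W$ for all $\nu$ between $\min(n,n')$ and $\max(n,n')+\ell$. For the first family, \eqref{e:dS} gives
\[
\Psi=\int_{n'}^n\!\int_0^\ell\big(\rho-(\nu+\nu')^2\big)^{-1/2}d\nu'\,d\nu .
\]
For the second, $\partial_\rho S=w/(2\rho)$ gives
\[
\partial_\rho\Psi=\frac{n'-n}{2\rho}\Big(\frac{n+n'}{w_n+w_{n'}}+\frac{n+n'+2\ell}{w_{n+\ell}+w_{n'+\ell}}\Big).
\]
Here $\ell n\le w_n^2-w_{n+\ell}^2\lesssim W^2$, so $\ell\rho=\ell n^2+\ell w_n^2\lesssim(n+\ell)W^2$. In both cases we find
\[
|\partial_\rho\Psi|\gtrsim\ell|n-n'|W^{-3},\qquad|\partial_\rho^{k+1}\Psi|\lesssim W^{-2k}|\partial_\rho\Psi| .
\]
Two integrations by parts bound the entry by $C(1+\ell|n-n'|/W)^{-2}$. Since $W\lesssim\lambda\beta$, Lemma~\ref{l:count} and Schur's test conclude the proof.
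\end{proof}

\section{Proof of Theorem~\ref{t:Lp}: regularity of position densities}\label{s:Lp}

\begin{lemma}\label{l:pieces}
A unit vector $f$ in the span of a block is a sum of functions $f_\iota$, attached to numbers $t=t_\iota>0$ of which at most two lie in any interval $[s,2s)$, such that
\[
\|f_\iota\|_{L^2}^2\lesssim\min(t,t^{-1}),\qquad\|f_\iota\|_{L^4}^4\lesssim\frac1{\beta^2(1+t)},\qquad1-r\lesssim\beta^2(1+t)\ \text{ on }\supp f_\iota .
\]
\end{lemma}

\begin{proof}
With $x=\lambda r\le\lambda$ we have $f=\sqrt{\lambda/\beta}\sum c_nJ_n(\lambda_nx/\lambda)e^{in\theta}$, where $\sum|c_n|^2\asymp1$. If $f_\iota=\sqrt{\lambda/\beta}\,F$, then
\[
\|f_\iota\|_{L^2}^2=(\lambda\beta)^{-1}\iint|F|^2x\,dx\,d\theta,\qquad\|f_\iota\|^4_{L^4}=\beta^{-2}\iint|F|^4x\,dx\,d\theta .
\]
Choose $\chi\in C_c^\infty(\frac12,2)$ with $\sum_{W\in2^\Z}\chi(\cdot/W)=1$, and put $d_n(x)=(1+x)^{1/3}+|x-n|$. We claim that
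\begin{equation}\label{e:split}
J_n\Big(\frac{\lambda_nx}\lambda\Big)=\sum_{W\ge(1+n)^{2/3}}\chi\Big(\frac{w_n}W\Big)\sqrt{\frac2{\pi w_n}}\sin\Big(S(n,x)+\frac\pi4\Big)+R_n(x),\qquad|R_n|\lesssim\frac1{d_n},
\end{equation}
the sum being zero for $x\le n$. If $x\le n$ or $w_n\le4(1+n)^{2/3}$, both the sum and the left side are $O(1/d_n)$, the latter by Lemma~\ref{l:bessel}(i). Otherwise the cutoffs add up to $1$, $S\gtrsim1$, and $d_n\asymp w_n^2/x\lesssim\lambda\beta^2$. Replacing $\lambda_n$ by $\lambda$ then costs $O(1/(\lambda\beta))$, and the error in Lemma~\ref{l:bessel}(ii) is $O(w_n^{-1/2}S^{-1})=O(d_n^{-1}S^{-1/2})$. This proves \eqref{e:split}.

\emph{Main terms.} Let $F$ be the contribution of a given $W$, and $t=W/(\lambda\beta)$. Only $t\lesssim1$ occurs, $1-r\le4\beta^2$ on the support, and $\iint|F|^2x\,dx\,d\theta\lesssim W$. For the $L^4$ norm it suffices, by conjugation, to consider $F=\sum c_ng_ne^{in\theta}$. Then
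\[
\iint|F|^4x\,dx\,d\theta\le2\pi\sum_{\ell\in\Z}\int_0^\infty\Big|\sum_nc_{n+\ell}\overline{c_n}\,g_{n+\ell}\overline{g_n}\Big|^2x\,dx\lesssim1 .
\]
We used Lemma~\ref{l:orth} for $\ell\ne0$, and Minkowski's inequality with $\int|g_n|^4x\,dx\lesssim1$ for $\ell=0$.

\emph{Remainders.} For dyadic $h\ge1$ let $F=\sum c_nR_n\one_{\{h\le d_n<2h\}}e^{in\theta}$ and $t=h\lambda^{-1/3}$. Recall that $\beta\gtrsim\lambda^{-1/3}$. On the support, $1-r\lesssim\beta^2+h/\lambda\lesssim\beta^2(1+t)$. The set $\{x\le\lambda:d_n(x)<2h\}$ has measure $O(h^4\min(1,t^{-3}))$ for $x\,dx$. This gives $\|f_\iota\|_{L^2}^2\lesssim t^2\min(1,t^{-3})$.

For fixed $x$, the integers $n$ present in $F$ lie in an interval of length $4h$. By Lemma~\ref{l:count}, each $\ell\ne0$ is a difference of two of them in $O(1+h^2/(\lambda\beta))=O(1+t^2)$ ways. By Cauchy--Schwarz, $\int|F|^4d\theta\lesssim(1+t^2)(\int|F|^2d\theta)^2$. Minkowski's inequality in $x$ now gives $\iint|F|^4x\,dx\,d\theta\lesssim(1+t^2)\min(1,t^{-3})$.
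\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Lp}]
We may assume $p>2$. Write $\frac12-\frac1p=\frac\vartheta4$ with $0<\vartheta<1$. We interpolate between $L^2$ and $L^4$ in Lemma~\ref{l:pieces} and sum over $\iota$. For $f$ in the span of a block this gives
\begin{equation}\label{e:blockLp}
\|f\|_{L^p}\lesssim\beta^{-\vartheta/2}\|f\|,\qquad
\eps^{\vartheta/4}\|f\|_{L^p(A_\eps\setminus A_{\eps/2})}\lesssim\min\Big(\Big(\frac\eps{\beta^2}\Big)^{\vartheta/4},\Big(\frac{\beta^2}\eps\Big)^{(1-\vartheta)/2}\Big)\|f\| .
\end{equation}
In the second estimate only the pieces with $\eps\lesssim\beta^2(1+t)$ contribute.

Now let $f$ have energies in $[\lambda^2-1,\lambda^2]$. The case $\lambda\le\lambda_0$ is finite dimensional. Otherwise, using complex conjugation, we may assume that only modes with $n_a\ge0$ occur. Then $f$ is an orthogonal sum of functions in the spans of the blocks $\cB(\lambda,2^{-j})$. By \eqref{e:blockLp} and Young's inequality, the numbers $\eps^{\vartheta/4}\|f\|_{L^p(A_\eps\setminus A_{\eps/2})}$, for dyadic $\eps\le1$, form a sequence of norm $O(\|f\|)$ in $\ell^2$, hence in $\ell^p$. This is \eqref{e:Zyg}.

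For $u=e^{-itH_0}u^0$ put $u_N=\one_{(N-1,N]}(H_0)u$. Let $g$ be a Schwartz function with $|g|\ge1$ on $[0,T]$ and $\widehat g$ compactly supported. The time frequencies of the functions $gu_N$ have bounded overlap, so
\[
\int_0^T|u(t,z)|^2dt\lesssim\sum_N\int_\R|g(t)u_N(t,z)|^2dt .
\]
Minkowski's inequality in $L^{p/2}$ and \eqref{e:Zyg} give \eqref{e:LpL2} for $F=0$. Duhamel's formula and Minkowski's inequality give the general case.
\end{proof}

Let $\Pi_\beta$ be the orthogonal projection onto the modes with $\beta_a\ge\beta$. In a unit window these modes meet only $O_\beta(1)$ of the blocks above. The first estimate in \eqref{e:blockLp} and the same argument give, for any bounded interval $I$,
\begin{equation}\label{e:L3}
\|e^{-itH_0}\Pi_\beta v\|_{L^3(\D;L^2(I))}\le C_{\beta,I}\|v\| .
\end{equation}

\section{Observation of glancing modes}\label{s:glancing}

In the next proposition the constant stays bounded as the window grows. This will allow us to neglect the potential in the glancing regime.

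\begin{proposition}\label{p:glancing}
Let $\omega$ be thick at the boundary. There is $C_0$, depending only on $\delta(\omega)$, such that for all small $\beta_0>0$ the following holds. If $f$ is a combination of modes with $\beta_a<\beta_0$ whose energies lie in an interval of length $1/\beta_0$, then $\|f\|\le C_0\|f\|_{L^2(\omega)}$.
\end{proposition}

The proof rests on two lemmas. The first treats a single block, and the second separates the blocks.

\begin{lemma}\label{l:layer}
For every $\delta>0$ there is $c>0$ such that $\int_F|f|^2dz\ge c\|f\|^2$ for every block $\cB(\lambda,\beta)$, every $f$ in its span, and every measurable $F\subset A_{\beta^2/4}$ with $|F|\ge\delta\beta^2$.
\end{lemma}

\begin{lemma}\label{l:hardy}
Let $\varphi\in C_c^\infty(\R)$ and $\delta,\eta>0$. There is $C$ such that, for every finite sum $g(y)=\sum c_le^{i\xi_ly}$ with all $\xi_l\ge0$ and every $F\subset[-1,1]$ with $|F|\ge\delta$,
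\[
\Big|\sum\varphi(\xi_l)c_l\Big|^2\le C\int_F|g|^2dy+\eta\int_\R\frac{|g(y)|^2}{1+y^2}\,dy .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:glancing}]
Write $f=\sum c_a\psi_a$ and $\delta=\delta(\omega)$, and let $\lambda^2$ be the largest energy present. By Lemma~\ref{l:bessel}(iii), $\lambda\gtrsim\beta_0^{-3}$. For small $\beta_0$ it follows that $\lambda\ge\lambda_0$, and that $0<1-|n_a|/\lambda\le\beta_0^2$ for the modes present. By conjugation we may assume that those with $n_a>0$ carry at least half of $\|f\|^2$.

Choose a real $\varphi\in C_c^\infty(1,4)$ with $\sum_{j\in\Z}\varphi(2^js)^2=1$ for $s>0$. For $\beta^2\in2^\Z$ with $\beta\le\beta_0$, put $N=\lambda\beta^2$ and
\[
f_\beta=\sum\varphi\big((\lambda-n_a)/N\big)c_a\psi_a .
\]
Then $f_\beta$ is in the span of $\cB(\lambda,\beta)$, and $\|f\|^2\le2\sum_\beta\|f_\beta\|^2$.

Let $\eps=\beta^2/4$ and $A'_\beta=A_\eps\setminus A_{\delta\eps/(4\pi)}$, so that $|\omega\cap A'_\beta|\ge\delta\eps/2$. For $z\in A'_\beta$ let $F(z)=\{y\in[-1,1]:e^{-iy/N}z\in\omega\}$, and let $F_\beta$ be the set of $z\in A'_\beta$ with $|F(z)|\ge\delta/(4\pi)$. Since $\int_{A'_\beta}|F(z)|\,dz=2|\omega\cap A'_\beta|$, we have $|F_\beta|\ge\delta\eps/4$.

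For $z\in F_\beta$ we apply Lemma~\ref{l:hardy} to the set $F(z)$ and to $g(y)=e^{i\lambda y/N}f(e^{-iy/N}z)$. The frequencies of $g$ are the numbers $(\lambda-n_a)/N\ge0$, and the left side is $|f_\beta(z)|^2$. Integrating over $F_\beta$ and using Lemma~\ref{l:layer}, we obtain
\[
c(\delta)\|f_\beta\|^2\le\int_{F_\beta}|f_\beta|^2\le C(\delta,\eta)\int_{\omega\cap A'_\beta}|f|^2+\pi\eta\int_{A'_\beta}|f|^2 .
\]
The overlap of the annuli $A'_\beta$ is bounded in terms of $\delta$. We sum over $\beta$ and choose $\eta=\eta(\delta)$ small enough to absorb the last term.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:layer}]
Equip $A=A_{\beta^2/4}$ with the measure $m=\beta^{-2}dz$, whose total mass is at most $2$. Let $\mu_k(\delta)$ be the infimum, over all blocks and all $F\subset A$ with $m(F)\ge\delta$, of the $k$-th smallest eigenvalue of the form $\int_F|f|^2dz$ on the span of the block. This eigenvalue is taken to be $1$ if the block has fewer than $k$ elements. We prove:
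\begin{itemize}
\item[(a)] for every $\delta>0$ there is $k$ with $\mu_k(\delta)>0$;
\item[(b)] if $\mu_{k+1}(\delta)>0$, then $\mu_k(\delta+2\gamma)>0$ for every $\gamma>0$.
\end{itemize}
Starting from (a) at $\delta/2$ and applying (b) finitely many times gives $\mu_1(\delta)>0$, which is the lemma.

\emph{Proof of} (a). By \eqref{e:diag}, the diagonal entries of the matrix $(\int_F\psi_n\overline{\psi_{n'}})$ are $\gtrsim\delta^3$. It suffices to bound the Hilbert--Schmidt norm of the off-diagonal part. On $A$ we have $w_n\asymp\lambda\beta$, with $x=\lambda r$. Lemma~\ref{l:bessel} and \eqref{e:K} give
\[
\psi_n=\kappa_n\sqrt{\lambda/\beta}\;w_n^{-1/2}\sin\big(S(n,x)+\tfrac\pi4\big)e^{in\theta}+O\big((\beta K)^{-1}\big),
\]
with constants $\kappa_n\asymp1$. The errors change each of the $O(K^2)$ entries by $O(1/K)$, which is acceptable. Take $W=\lambda\beta$ in Lemma~\ref{l:orth}, with $\chi(w_n/W)=1$ on $A$. The main part of the entry $(n+\ell,n)$ is a bounded combination of the four integrals
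\[
(\lambda\beta)^{-1}\int h_\ell\,g^\pm_{n+\ell}\,g^\pm_n\,x\,dx,\qquad h_\ell(x)=\int\one_F(xe^{i\theta}/\lambda)e^{i\ell\theta}d\theta,
\]
where $g^+=g$ and $g^-=\overline g$. By Lemma~\ref{l:orth} and Parseval's identity, the sum of their squared moduli over $n$ and $\ell\ge1$ is $\lesssim(\lambda\beta)^{-2}\sum_\ell\int|h_\ell|^2x\,dx\lesssim m(F)\le2$.

\emph{Proof of} (b). Put $C_1=(18/\mu_{k+1}(\delta))^{1/2}$ and $C_2=(\sqrt2+C_1)^2$. Fix $\Lambda>1$ with $kC_2\Lambda^{-2}\le\gamma/4$, and fix a small $s_0>0$. Suppose that $\mu_k(\delta+2\gamma)=0$. Then there are a block, a set $F$ with $m(F)\ge\delta+2\gamma$, and orthonormal $f_1,\dots,f_k$ in the span of the block, such that $\int_F\rho^2dm$ is as small as we wish, where $\rho=\beta(\sum|f_i|^2)^{1/2}$. Let $Y$ be the span of the $f_i$. For $f\in Y$ we have $\beta|f|\le\rho\|f\|$ pointwise.

Let $Z_s=\{z\in A:\rho\le s\}$. By the pigeonhole principle, one of the numbers $s=s_0\Lambda^{-j}$, $1\le j\le\lceil8/\gamma\rceil$, satisfies $m(Z_{\Lambda s}\setminus Z_s)\le\gamma/4$. Write $Z=Z_s$. If $\int_F\rho^2dm$ is small enough, Chebyshev's inequality gives $m(Z)\ge\delta+\gamma$. Let $R_\tau$ be the rotation of angle $\tau$, and let $e(\tau)=m(Z\setminus R_\tau Z)$. This function is continuous and $e(0)=0$.

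Suppose that $e(\tau)\le\gamma$, so that $m(Z\cap R_\tau Z)\ge\delta$. Let $g\in R_\tau Y$ be a unit vector, let $g^\perp$ be its component orthogonal to $Y$, and let $d=\|g^\perp\|$. On $Z\cap R_\tau Z$ we have $\beta|g^\perp|\le2s$. If $d>0$, every unit vector $f$ of the $(k+1)$-dimensional space $Y\oplus\mathbb Cg^\perp$ satisfies $\beta|f|\le3s/d$ on this set. The min--max principle gives $\mu_{k+1}(\delta)\le18s^2/d^2$. Thus $d\le C_1s$, and
\begin{equation}\label{e:rotsmall}
\int_Z|g|^2dz\le(\sqrt2\,s+d)^2\le C_2s^2\qquad\text{for all unit vectors }g\in R_\tau Y .
\end{equation}
Hence $\int_Z(R_\tau\rho)^2dm\le kC_2s^2$, and $m(Z\setminus R_\tau Z_{\Lambda s})\le\gamma/4$. By the choice of $s$, $e(\tau)\le\gamma/2$.

By continuity, $e(\tau)\le\gamma/2$ for all $\tau$, so \eqref{e:rotsmall} holds for all $\tau$. Apply it to $g=R_\tau f_1$, where $f_1=\sum c_n\psi_n$, and average over $\tau$. We get $\sum|c_n|^2\int_Z|\psi_n|^2dz\le C_2s_0^2$. The left side is $\gtrsim\delta^3$ by \eqref{e:diag}, a contradiction if $s_0$ is small.
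\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:hardy}]
The function $G(y)=g(y)/(y+i)$ belongs to the Hardy space $H^2$ of the upper half-plane. Moreover $\sum\varphi(\xi_l)c_l=\int Gh\,dy$ for a Schwartz function $h$ depending only on $\varphi$. If the lemma fails, there are unit vectors $G_j\in H^2$ and sets $F_j\subset[-1,1]$ with $|F_j|\ge\delta$, $\int_{F_j}|G_j|^2\to0$ and $|\int G_jh|^2\ge\eta$.

For $\operatorname{Im}\zeta>0$, $\log|G_j(\zeta)|$ is at most the Poisson integral of $\log|G_j|$. By Jensen's inequality the contribution of $F_j$ tends to $-\infty$, and that of the complement is bounded above. So $G_j\to0$ pointwise in the half-plane, hence weakly in $L^2(\R)$. This is a contradiction.
\end{proof}

\section{Structure of the propagator away from glancing}\label{s:structure}

In this section and the next, $V\in C([0,T];L^\infty(\D;\R))$. Inequality \eqref{e:obs} says that the Gramian
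\[
G=\int_\cT U_V(t)^*\one_\omega U_V(t)\,dt
\]
has a positive lower bound. For $g\in L^1(\R)$ and $b\in L^\infty(\D)$ put
\[
B[g,b]=\int g(t)e^{itH_0}be^{-itH_0}dt,\qquad\text{so that}\quad\langle B[g,b]\psi_a,\psi_{a'}\rangle=\widehat g(E_a-E_{a'})\langle b\psi_a,\psi_{a'}\rangle .
\]
Let $t_l=lT/N$ and $I_l=[t_l,t_{l+1})$. Define $W_{N,0}=1$ and $W_{N,l+1}=(1-iB[\one_{I_l},V(t_l)])W_{N,l}$. This is Euler's scheme for $e^{itH_0}U_V(t)$, and the error at each step is $o(1/N)$ in operator norm. Hence, as $N\to\infty$,
\begin{equation}\label{e:euler}
\max_l\sup_{t\in I_l}\|e^{itH_0}U_V(t)-W_{N,l}\|\to0,\qquad
\Big\|G-\sum_{l<N}W_{N,l}^*B[\one_{\cT\cap I_l},\one_\omega]W_{N,l}\Big\|\to0 .
\end{equation}

\subsection{Quasi-local operators}
Let $d(a,a')=|n_a-n_{a'}|+|E_a-E_{a'}|$. By Lemma~\ref{l:bessel}(iv), a ball of radius $R$ contains $O_R(1)$ modes. If $a\to\infty$ and $d(a,a')$ stays bounded, then $\beta_a-\beta_{a'}\to0$.

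A \emph{band operator} is a bounded operator whose matrix entries in the basis $(\psi_a)$ vanish unless $d(a,a')\le R$ and $\beta_a,\beta_{a'}\ge1/R$, for some $R$. Let $\fA$ be the norm closure of the algebra of band operators. We call $B$ \emph{quasi-local} if $B\fA+\fA B\subset\fA$, or equivalently if $B\Pi_\beta,\Pi_\beta B\in\fA$ for all $\beta>0$. The quasi-local operators form a norm-closed $*$-algebra which contains the bounded diagonal operators.

\begin{lemma}\label{l:local}
The operators $B[g,b]$, $U_V(t)$ and $G$ are quasi-local. Let $\varphi\in C([0,1])$ vanish near $0$, and define $\Phi\psi_a=\varphi(\beta_a)\psi_a$. Then $[B,\Phi]$ is compact for every quasi-local $B$.
\end{lemma}

\begin{proof}
Since $\|B[g,b]\|\le\|g\|_{L^1}\|b\|_{L^\infty}$, we may assume that $g$ is bounded and compactly supported. Then \eqref{e:L3} gives $\|B[g,b]\Pi_\beta\|\le C_{g,\beta}\|b\|_{L^6}$. To show that $B[g,b]\Pi_\beta\in\fA$ we may therefore replace $b$ by a polynomial in $z,\bar z$, and afterwards $g$ by a function with $\widehat g$ compactly supported. Now $B[g,b]\Pi_\beta$ is a band operator. Taking adjoints, we see that $B[g,b]$ is quasi-local. By \eqref{e:euler}, so are $U_V(t)$ and $G$.

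If $\varphi=0$ on $[0,\beta]$, the commutator $[B,\Phi]$ is unchanged when $B$ is replaced by $\Pi_\beta B+B\Pi_\beta-\Pi_\beta B\Pi_\beta\in\fA$. The commutator of $\Phi$ with a band operator is a band operator whose entries tend to zero, so it is compact.
\end{proof}

\subsection{The limit models}
A \emph{model} of angle $\alpha\in(0,\pi)$ consists of a Hilbert space with an orthonormal basis $(e_m)$, a self-adjoint operator $P$, and a map $b\mapsto b_\alpha$ from $L^\infty(\D)$ to multiplication operators. There are two kinds.
\begin{itemize}
\item In the \emph{scalar} model the space is $\mathbb Ce_0$, $P=0$, and $b_\alpha=\int b\,d\sigma_\alpha$, with $\sigma_\alpha$ as in \eqref{e:sigma}.
\item A \emph{periodic} model requires $\alpha=\pi p/q$, in lowest terms, and depends on a parameter $\mu\in\R$. The space is $L^2(\R/2\pi\Z,dy/2\pi)$ with $e_m=e^{imy}$. We set $Pe_m=(\mu m-\kappa m^2)e_m$ with $\kappa=q^2/\sin^2\alpha$. With $\vartheta(r)=\arccos(\cos\alpha/r)$, we set
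\[
b_\alpha(y)=\frac1{2q\sin\alpha}\sum_{l=1}^q\sum_\pm\int_{|\cos\alpha|}^1b\big(re^{i(y+2\pi l)/q\pm i\vartheta(r)}\big)\frac{r\,dr}{\sqrt{r^2-\cos^2\alpha}} .
\]
\end{itemize}
The last expression is the average of $b$ over a closed billiard orbit. The map $b\mapsto b_\alpha$ preserves positivity and constants, and in a periodic model
\begin{equation}\label{e:balpha}
\langle b_\alpha e_m,e_{m'}\rangle=\int b\,e^{i\ell\theta}\cos(\ell\vartheta(r))\,d\sigma_\alpha,\qquad\ell=q(m-m').
\end{equation}
Let $U^\infty(t)$ be the propagator of $i\partial_tv=(P+V(t)_\alpha)v$, and let $G^\infty=\int_\cT U^\infty(t)^*(\one_\omega)_\alpha U^\infty(t)\,dt$.

\begin{proposition}\label{p:structure}
Let $(a_j)$ be modes with $E_{a_j}\to\infty$ and $\inf\beta_{a_j}>0$. After extraction of a subsequence, there are a model and distinct modes $a_{j,m}$, defined for each index $m$ of the model when $j$ is large, such that:
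\begin{itemize}
\item[(i)] for every $R$ and all large $j$, each mode within distance $R$ of $a_j$ is some $a_{j,m}$ with $|m|\le R$;
\item[(ii)] $\langle G\psi_{a_{j,m}},\psi_{a_{j,m'}}\rangle\to\langle G^\infty e_m,e_{m'}\rangle$ for all $m,m'$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Energies.} We may assume that $n_{a_j}/\lambda_{a_j}\to\cos\alpha$, with $0<\alpha<\pi$. Label each mode by $(n,k)=(n_a,k_a+\max(0,-n_a))$. Since $J_{-n}=(-1)^nJ_n$ and $S(-n,x)=S(n,x)+n\pi$, Lemma~\ref{l:bessel}(ii) applies to both signs of $n$, with errors expressed through $S(|n|,x)$. Define $\mathcal E$ by $\mathcal E(\nu,S(\nu,x))=x^2$. It is smooth and homogeneous of degree $2$ on the cone $\{(\nu,s):s>\pi\max(0,-\nu)\}$. For modes with $\beta_a$ bounded below, the lemma gives
\[
E_a=\mathcal E\big(n,(k-\tfrac14)\pi\big)+h(n/\lambda_a)+O(1/\lambda_a),
\]
with $h$ continuous on $(-1,1)$.

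Let $(n_j,k_j)$ be the label of $a_j$, and fix $(\ell,l)\in\Z^2$. By Taylor's formula and \eqref{e:dS}, the energy of the mode labelled $(n_j+\ell,k_j+l)$ is
\[
E_{a_j}+\frac{2x_j}{\sin\alpha_j}(\alpha_j\ell+\pi l)+\mathcal Q(\ell,l)+o(1).
\]
Here $x_j\to\infty$ and $\alpha_j\to\alpha$ do not depend on $(\ell,l)$, and $\mathcal Q$ is a quadratic form. The increment tends to infinity unless $\alpha\ell+\pi l=0$. If $\alpha\ell+\pi l=0$, we differentiate $S(\nu,x)=s$ twice in the direction $(\ell,\pi l)$. This gives $x'=0$ and $\ell^2/w+(w/x)x''=0$, whence $\mathcal Q(\ell,l)=xx''=-\ell^2/\sin^2\alpha$.

If $\alpha=\pi p/q$, put $\mu_j=2x_j(\alpha_jq-\pi p)/\sin\alpha_j$. If $\mu_j$ has a finite limit $\mu$ along a subsequence, we take the corresponding periodic model and let $a_{j,m}$ be the mode labelled $(n_j+qm,k_j-pm)$. Then
\begin{equation}\label{e:energies}
E_{a_{j,m}}-E_{a_j}\to\mu m-\kappa m^2 .
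\end{equation}
In all other cases we take the scalar model and $a_{j,0}=a_j$. Since $S$ is Lipschitz, modes at bounded distance have labels at bounded distance. This proves (i).

\emph{Matrix elements.} Uniformly for $|\cos\alpha|+\eps\le r\le1$,
\[
\psi_{a_{j,m}}=\frac{\sin(S_{j,m}(r)+\pi/4)\,e^{i(n_j+qm)\theta}}{(\pi\sin\alpha)^{1/2}(r^2-\cos^2\alpha)^{1/4}}+o(1),
\]
where $S_{j,m}(r)=S(n_j+qm,\lambda_{a_{j,m}}r)=S_{j,0}(r)-qm\vartheta(r)+o(1)$. In the scalar model only $m=0$ occurs. The product of two of these sines is $\frac12\cos(S_{j,m}-S_{j,m'})+\frac12\sin(S_{j,m}+S_{j,m'})$. The second term tends to zero weak-$*$ in $L^\infty$, by nonstationary phase. Since $\sigma_\alpha$ has mass $1$, it follows that the limiting mass of $|\psi_{a_{j,m}}|^2$ in $\{r\le|\cos\alpha|+\eps\}$ tends to $0$ with $\eps$. By \eqref{e:balpha},
\begin{equation}\label{e:elements}
\langle b\psi_{a_{j,m}},\psi_{a_{j,m'}}\rangle\to\langle b_\alpha e_m,e_{m'}\rangle\qquad\text{for all }b\in L^\infty(\D).
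\end{equation}

\emph{Products.} Say that a quasi-local $B$ has limit $B^\infty$ if its matrix elements converge as in (ii). This relation is compatible with sums, adjoints and norm limits. It is also compatible with products: in the matrix product, the modes at distance greater than $R$ from $a_j$ contribute $o(1)$ as $R\to\infty$, uniformly in $j$, and the others are described by (i). By \eqref{e:energies} and \eqref{e:elements}, $B[g,b]$ has limit $\int g(t)e^{itP}b_\alpha e^{-itP}dt$. Since \eqref{e:euler} holds in the model too, $G$ has limit $G^\infty$.
\end{proof}

\section{Proof of Theorems~\ref{t:static} and~\ref{t:dynamic}: observable sets}\label{s:obs}

We assume that $|\cT|>0$, and that either $\cT=(0,T)$ or $V$ is independent of $t$. We write $\|\cdot\|_\cT$ for the $L^2$ norm over $\cT$ of a function with values in a Hilbert space.

\subsection{From spectral windows to solutions}

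\begin{lemma}\label{l:window}
Given $\cT$, $M$ and $C_0$, there is $L$ with the following property. Let $P$ be a self-adjoint operator with a basis of eigenvectors, $\Pi$ an orthogonal projection commuting with $P$, and $\mathcal O$ an operator of norm at most $1$. Assume that $\|f\|\le C_0\|\mathcal Of\|$ whenever $f=\Pi f$ has $P$-spectrum in an interval of length $L$. Then every solution of $i\partial_tu=(P+W(t))u$, with $W(t)$ self-adjoint of norm at most $M$, satisfies
\begin{equation}\label{e:window}
\tfrac12|\cT|^{1/2}\|u(0)\|\le C_0\|\mathcal Ou\|_\cT+(1+C_0)\|(1-\Pi)u\|_\cT .
\end{equation}
\end{lemma}

\begin{proof}
Let $\|u(0)\|=1$ and $Y(t)=\one_\cT(t)e^{itP}u(t)$. As $e^{itP}u(t)$ is $M$-Lipschitz,
\[
\|Y(\cdot+s)-Y\|_{L^2(\R)}\le|\cT\triangle(\cT-s)|^{1/2}+M|s||\cT|^{1/2}.
\]
Hence $Y=Y_1+Y_2$, where $\widehat Y_1$ is supported in $[-L/2,L/2]$ and $\|Y_2\|_{L^2(\R)}\le\eps(L)$. Here $\eps(L)\to0$ as $L\to\infty$, at a rate depending only on $\cT$ and $M$. Every value of the Fourier transform of $v_1=e^{-itP}\Pi Y_1$ satisfies the hypothesis, so $\|v_1\|_{L^2(\R)}\le C_0\|\mathcal Ov_1\|_{L^2(\R)}$. Since $v_1$ is within $\eps(L)$ of $\one_\cT\Pi u$,
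\[
\|\Pi u\|_\cT\le C_0\|\mathcal O\Pi u\|_\cT+(1+C_0)\eps(L).
\]
As $\|u\|_\cT=|\cT|^{1/2}$, it suffices to choose $L$ with $(1+C_0)\eps(L)\le\frac12|\cT|^{1/2}$.
\end{proof}

\subsection{Unique continuation}\label{s:uc}
We first recall an argument used in \cite{BZh1,BZh2}. If $H$ is self-adjoint and bounded from one side, then $\langle e^{-itH}u^0,f\rangle$ extends, after multiplication by an exponential, to a bounded holomorphic function on a half-plane. If it vanishes on $\cT$, it vanishes on $\R$. So, for time-independent potentials, a solution which vanishes on a set for $t\in\cT$ vanishes on that set for all $t$. This applies on the disk and in the models.

In particular, \eqref{UCP} holds if $V\in L^\infty(\D;\R)$ and $|\omega|>0$. Indeed, averaging $e^{iEt}u(t)$ over long intervals shows that the component of $u^0$ in each eigenspace of $H_0+V$ vanishes on $\omega$. An eigenfunction which vanishes on a set of positive measure has a zero of infinite order \cite{dFG}, and is then zero by Carleman's theorem \cite{Car}.

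In one dimension, unique continuation from open sets holds for all bounded potentials \cite{Isa}. We need the following version.

\begin{lemma}\label{l:uc1}
A solution $v$ of a periodic model which vanishes on $\cT\times F$, with $|F|>0$, is zero.
\end{lemma}

\begin{proof}
By the above we may assume that $\cT=(0,T)$. Lift $v$ to $y\in\R$, remove the first order term by a gauge transformation, and make an affine change of time. We obtain $v\in L^2_{\rm loc}$ with $|Qv|\le M|v|$ on $(-T',T')\times\R$, where $Q=i\partial_t+\partial_y^2$. After a translation, $1$ and $1+2\pi$ are density points of $F$. For $g\in C_c^\infty(-T',T')$, the function $\int gv\,dt$ belongs to $H^2_{\rm loc}\subset C^1$ and vanishes a.e. on $F$. It therefore vanishes with its derivative at these two points. Hence $\tilde v=\one_{(1,1+2\pi)}(y)v$ also satisfies $|Q\tilde v|\le M|\tilde v|$.

Let $\Psi=\tau(y^2-\Lambda t^2)$, with $\Lambda=4(1+2\pi)^2/T'^2$. The commutator of the symmetric and antisymmetric parts of $e^\Psi Qe^{-\Psi}$ is $-8\tau\partial_y^2+32\tau^3y^2-2\tau\Lambda$. For large $\tau$, this gives $\tau^3\|e^\Psi f\|^2\le\|e^\Psi Qf\|^2$ for test functions $f$ supported in $\{y>1/2\}$. By mollification the inequality applies to $f=\chi(t)\tilde v$, where $\chi\in C_c^\infty(-T',T')$ equals $1$ for $|t|\le T'/2$. Since $\Psi\le0$ on $\supp(\chi'\tilde v)$, we get $(\tau^3-2M^2)\|e^\Psi\chi\tilde v\|^2\le C$. Letting $\tau\to\infty$ shows that $\tilde v=0$ for small $|t|$. Conservation of the norm gives $v=0$.
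\end{proof}

\subsection{Sufficiency of thickness}
In this subsection $\delta=\delta(\omega)>0$.

\begin{lemma}\label{l:models}
There is $c_0>0$ such that $G^\infty\ge c_0$ for every model.
\end{lemma}

\begin{proof}
The density of $\sigma_\alpha$ is at least $(2\pi\sin^2\alpha)^{-1}$ on $A_{1-|\cos\alpha|}$. Hence $\sigma_\alpha(\omega)\ge\delta/(4\pi)$, which settles the scalar models.

In a periodic model, $b=(\one_\omega)_\alpha$ takes values in $[0,1]$ and has mean at least $\delta/(4\pi)$. Thus $\int b(y)(1-\cos(ly+y_0))\,dy\gtrsim\delta^3$ for all integers $l\ne0$ and all $y_0$. So there is $C_0=C_0(\delta)$ such that $\|f\|\le C_0\|\sqrt bf\|$ for every combination $f$ of two basis vectors. Let $L$ be given by Lemma~\ref{l:window}, with $M=\|V\|_{L^\infty}$.

Suppose that $\kappa>L$. By concavity, an interval of length $L$ contains $\mu m-\kappa m^2$ for at most two integers $m$. Lemma~\ref{l:window} with $\Pi=1$ and $\mathcal O=\sqrt b$ gives a uniform bound.

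Only finitely many angles have $\kappa\le L$; fix one of them. Conjugating by some $e^{imy}$ and adding a constant to $P$, we may assume that $|\mu|\le\kappa$. An interval of length $L$ then contains $\mu m-\kappa m^2$ for at most two integers with $|m|>L+1$. So \eqref{e:window} holds with $1-\Pi$ the projection onto $|m|\le L+1$. If there were no uniform bound, we would find parameters $\mu_j\to\mu$ and solutions $v_j$ of norm $1$ with $\|\sqrt bv_j\|_\cT\to0$. Each Fourier coefficient of $v_j$ is Lipschitz in $t$, uniformly in $j$. A subsequence thus converges weakly, for every $t$, to a solution $v$ with parameter $\mu$, and $\|\sqrt bv\|_\cT=0$. Since $1-\Pi$ has finite rank, \eqref{e:window} shows that $v\ne0$. This contradicts Lemma~\ref{l:uc1}.
\end{proof}

\begin{lemma}\label{l:nonglancing}
Let $\beta>0$. If $v_j=\Pi_\beta v_j$, $\|v_j\|=1$ and $v_j\rightharpoonup0$, then $\liminf\langle Gv_j,v_j\rangle\ge c_0$.
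\end{lemma}

\begin{proof}
We may assume that $\langle Gv_j,v_j\rangle$ converges and, after changing $v_j$ by $o(1)$, that the lowest energy in $v_j$ tends to infinity. Given $\eps>0$, choose a band operator $B$, with parameter $R$, within $\eps$ of $\Pi_\beta G\Pi_\beta$. Cut the $(n,E)$-plane into squares $Q$ of side $R'$, along a grid translated uniformly at random. Let $P_Q$ project onto the modes in $Q$. Two modes within distance $R$ are separated with probability at most $R/R'$. By Schur's test, $\|B-\mathbb E\sum_QP_QBP_Q\|\le\eps$ for large $R'$. Therefore
\[
\mathbb E\sum_Q\langle GP_Qv_j,P_Qv_j\rangle\le\langle Gv_j,v_j\rangle+3\eps .
\]
Since $\sum_Q\|P_Qv_j\|^2=1$, there is a unit vector $v_j'=\Pi_\beta v'_j$, carried by a single square, with $\langle Gv'_j,v'_j\rangle\le\langle Gv_j,v_j\rangle+3\eps$. Apply Proposition~\ref{p:structure} to modes $a_j$ present in $v'_j$. Along a subsequence, $v'_j$ is a combination of the $\psi_{a_{j,m}}$ with $|m|\le2R'$, and Lemma~\ref{l:models} gives $\liminf\langle Gv'_j,v'_j\rangle\ge c_0$. Finally, let $\eps\to0$.
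\end{proof}

We can now prove \eqref{e:obs}. Property \eqref{UCP} holds, by hypothesis in Theorem~\ref{t:dynamic} and by Section~\ref{s:uc} in Theorem~\ref{t:static}. Thus $\ker G=0$. If \eqref{e:obs} fails, there are unit vectors $v_j$ with $Gv_j\to0$, and necessarily $v_j\rightharpoonup0$.

Let $\Phi$ be as in Lemma~\ref{l:local}. Since $[G,\Phi]$ is compact, $G\Phi v_j\to0$. Lemma~\ref{l:nonglancing} then forces $\Phi v_j\to0$. Since $[U_V(t),\Phi]$ is compact, $\Phi U_V(t)v_j\to0$ for each $t$. As $\Phi$ is arbitrary, dominated convergence gives
\[
\|\Pi_{\beta_0}U_V(\cdot)v_j\|_\cT\to0\qquad\text{for every }\beta_0>0 .
\]
Take $C_0$ from Proposition~\ref{p:glancing}, then $L$ from Lemma~\ref{l:window}, then a small $\beta_0\le1/L$. The lemma applies with $P=H_0$, $\Pi=1-\Pi_{\beta_0}$ and $\mathcal O=\one_\omega$. For $u=U_V(\cdot)v_j$, the right side of \eqref{e:window} tends to zero. This is a contradiction. \qed

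\subsection{Necessity of thickness}
Assume that $\delta(\omega)=0$. There are positive $\eps_j,\eta_j\to0$ with $|\omega\cap A_{\eps_j}|\le\eta_j^2\eps_j$. Choose modes $a_j$ of rank $1$ such that $h_j:=\lambda_{a_j}^{-2/3}\asymp\eta_j\eps_j$. Let $\mathcal M_j(R)$ be the set of modes with $k_a\le R$ and $|E_a-E_{a_j}|\le R$. For large $j$ it has at most $2R$ elements, by Lemma~\ref{l:bessel}(iv). By parts (i) and (iii) of that lemma, these satisfy
\begin{equation}\label{e:whisper}
|\psi_a|^2\le C_R\frac{h_j}{(h_j+1-r)^2},\qquad\text{hence}\qquad\int_\omega|\psi_a|^2\le C'_R\Big(\frac{\eta_j^2\eps_j}{h_j}+\frac{h_j}{\eps_j}\Big)\to0 .
\end{equation}
Call a bounded sequence $(v_j)$ \emph{tight} if $\lim_{R\to\infty}\limsup_j\dist(v_j,\Span\mathcal M_j(R))=0$. By \eqref{e:whisper}, tight sequences tend to zero in $L^2(\omega)$. The operators which preserve tight sequences form a norm-closed algebra containing $e^{-itH_0}$.

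We claim that this algebra contains $B[g,b]$. It suffices to consider $B[g,b]\psi_a$ for $a\in\mathcal M_j(R)$, with $\supp\widehat g\subset[-R,R]$. For $R'\ge2R$, its component orthogonal to $\Span\mathcal M_j(R')$ has norm at most $\|g\|_{L^1}\sup_f|\langle b\psi_a,f\rangle|$. Here $f$ ranges over unit combinations of modes $a'$ with $k_{a'}>R'$ and $|E_{a'}-E_{a_j}|\le2R$. For large $j$ these modes have distinct $n_{a'}$, so they are orthogonal on every annulus. They also satisfy $\beta_{a'}^2\gtrsim R'^{2/3}h_j$. By \eqref{e:diag}, $\|f\|^2_{L^2(A_{\Lambda h_j})}\lesssim\Lambda R'^{-2/3}$ for any $\Lambda\ge1$. By \eqref{e:whisper}, the mass of $|\psi_a|^2$ outside $A_{\Lambda h_j}$ is $O_R(1/\Lambda)$. With $\Lambda=R'^{1/3}$ we find $|\langle b\psi_a,f\rangle|\le C_R\|b\|_{L^\infty}R'^{-1/6}$, which proves the claim.

By \eqref{e:euler}, the sequence $(U_V(t)\psi_{a_j})$ is tight for every $t$. Hence $\int_0^T\|U_V(t)\psi_{a_j}\|_{L^2(\omega)}^2dt\to0$, and \eqref{e:obs} fails. Since \eqref{e:obs} also implies \eqref{UCP}, both theorems are proved. \qed

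\section{Proof of Theorem~\ref{t:counter}: failure of unique continuation}\label{s:counter}

The notation of this section is independent of the previous ones. Write $P=i\partial_t+\Delta$ and $z=X+iY$. We start from an approximate solution whose error is very small and is supported in two strips. We remove the error by an iteration which stays inside the strips, and we then repair the solution near their ends.

\subsection{Norms and strips}
For functions of $(t,X,Y)$ and $\mu\ge1$ let
\[
\|f\|_\mu=\sum_\alpha\frac{\sup|\partial^\alpha f|}{\mu^{|\alpha|}(\alpha!)^2}.
\]
These norms decrease with $\mu$, and $\|fg\|_\mu\le\|f\|_\mu\|g\|_\mu$ by Leibniz's rule. All fixed cutoffs below take values in $[0,1]$ and belong to the Gevrey class of order $2$, so their norms are bounded for large $\mu$. We use the standard fact that $\|f\circ\kappa\|_{C\mu}\le C\|f\|_\mu$ for a fixed analytic change of variables $\kappa$ on a compact set. It follows from Cauchy's inequalities, applied to the Taylor polynomials of $f$ composed with $\kappa$.

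Choose $0<\theta_0<\theta_1<\theta_2<\theta_3<\pi/2$ with $\cos\theta_0<c$, and $s>0$ with $10s<\cos\theta_3$. We define two \emph{strips}, each with its own coordinates:
\begin{align*}
\Sigma_1&=\{s/2\le r\le1,\ \theta_0\le|\theta|\le\theta_3\},&(x,y)&=(1-r,\theta),\\
\Sigma_2&=\{2s\le X\le5s,\ |Y|\le1/2\},&(x,y)&=(Y+1/2,X).
\end{align*}
Both are disjoint from $\{X>c\}$. Each has the form $\{0\le x\le x_1,\ y\in J\}$, with $x_1\le1$ and $J$ a union of one or two intervals. After conjugation by $r^{1/2}$ in the case of $\Sigma_1$, the operator becomes
\[
P=i\partial_t+\partial_x^2+g_1(x)\partial_y^2+g_2(x),
\]
with $g_1,g_2$ analytic.

\subsection{Removing an error}

\begin{lemma}\label{l:step}
Let $\Sigma$ be one of the strips, $\mu$ a large integer, and $0<\eps\le1/\mu$. Let $J'$ be a compact set whose $1/\mu$-neighbourhood lies in $J$. Let $u,V,R$ be functions on $[0,T]\times\Sigma$ with
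\[
\|u\|_\mu\le\mu,\qquad\|V\|_\mu\le\mu,\qquad\|R\|_\mu\le\eps,\qquad\supp R\subset\{y\in J'\}.
\]
Then there are a function $w$ vanishing at $x=0$ and a real function $V'$, both supported in $\{\dist(y,J')\le1/\mu\}$, such that, with $R'=R+(P-V)w-V'(u+w)$,
\[
\|w\|_{\mu^{45}}+\|V'\|_{\mu^{45}}\le\mu^{45}\sqrt\eps,\qquad\|R'\|_{\mu^{45}}\le e^{-\mu}.
\]
\end{lemma}

\begin{proof}
We work with the conjugated operator, and with norms computed in the coordinates $(t,x,y)$. We show that, if $\|R\|_\mu\le a^2\le1$, one can achieve
\begin{equation}\label{e:goal}
\|w\|_{\mu^{22}}+\|V'\|_{\mu^{22}}\le a\mu^9,\qquad\|R'\|_{\mu^{22}}\le e^{-\mu}.
\end{equation}
The lemma follows by changing variables and applying this with $\mu^2$ in place of $\mu$ and $a^2=C\eps$.

\emph{Step 1: profiles.} Put $\xi=\mu^{10}$. For $0\le j\le\mu+1$, define $|f|_j$ like $\|f\|_\mu$, but with weight $\mu^2(1+1/\mu)^j$ for the derivatives in $t$ and $y$, and weight $\xi^2$ for the derivatives in $x$. These are algebra norms, decreasing with $j$. Let $\cL=P-V-\partial_x^2$. Since $\sup_k(k+2)^4(1+1/\mu)^{-k}\le C\mu^4$, we have
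\[
|\cL f|_{j+1}\le C\mu^8|f|_j .
\]
We consider finite sums $f=\sum_mf_m(t,x,y)e^{-im\xi^2t}$, regarded as lists of coefficients, and we set
\[
[f]_j=a^{-1}|f_0|_j+\sum_{m\ne0}|f_m|_j .
\]
The data $u,V,R$ have only the coefficient $m=0$. The operator $P-V$ acts on the coefficient $f_m$ as $\partial_x^2+m\xi^2+\cL$. From now on $\cL$ acts coefficient by coefficient.

\emph{Step 2: two ordinary differential equations.} Let $0<|m|\le\mu+2$ and $k=\sqrt{|m|}\,\xi$. The problem $\partial_x^2h+m\xi^2h=g$, $h|_{x=0}=0$, is solved by
\[
h=\int_0^x\frac{\sin k(x-x')}k\,g\,dx'\quad(m>0),\qquad h=\int_0^{x_1}\frac{e^{-k(x+x')}-e^{-k|x-x'|}}{2k}\,g\,dx'\quad(m<0).
\]
These formulas commute with $\partial_t$ and $\partial_y$, preserve supports in $y$, and give $\xi\sup|h|+\sup|\partial_xh|\le C\sup|g|$. Higher derivatives in $x$ are obtained from the equation. As $|m|\xi^2\le\xi^4/2$, we get
\begin{equation}\label{e:odem}
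|h|_j\le C\xi^{-1}|g|_j .
\end{equation}

For $m=0$ we solve instead, for two unknowns $h$ and $A$,
\begin{equation}\label{e:ode0}
\partial_x^2h+g=aA\sin(\xi x),\qquad h|_{x=0}=0,\qquad\xi^2|h|_j+a|A|_j\le C|g|_j .
\end{equation}
Let $\chi$ be a $\pi$-periodic cutoff, equal to $1$ near $\pi\Z$ and to $0$ near $\frac\pi2+\pi\Z$. Let $x^*$ be the point of $\frac\pi\xi\Z$ nearest to $x$, replaced by $x_1$ if it exceeds $x_1$. Put $F=\int_{x^*}^x(x-x')g\,dx'$. Then $\partial_x^2F=g$ and $\xi^2|F|_j+\xi|\partial_xF|_j\le C|g|_j$, the suprema being taken away from the jumps of $x^*$. We set $h=-\chi(\xi x)F$ and
\[
aA=\frac{1-\chi}{\sin}(\xi x)\,g-2\xi\,\frac{\chi'}{\sin}(\xi x)\,\partial_xF-\xi^2\,\frac{\chi''}{\sin}(\xi x)\,F .
\]
The three quotients are fixed periodic Gevrey functions, and $\chi(\xi x)$ vanishes near the jumps. So \eqref{e:ode0} holds, and supports in $y$ are again preserved.

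\emph{Step 3: iteration.} By mollifying an indicator function, choose $\zeta(y)$ equal to $1$ on $J'$, supported in its $1/\mu$-neighbourhood, with $|\zeta|_0\le2$. We start from $V'=0$ and $w=p$, where
\[
p=a\,\zeta(y)\sin(\xi x)\,e^{-i\xi^2t}.
\]
The residual $f=R+(P-V)w-V'(u+w)$ is then $R+\cL p$, and $[f]_1\le C_1a\mu^8$.

At step $j=1,\dots,\mu$, assume that $[f]_j\le C_1a\mu^83^{1-j}$, that $f_0$ and $V'$ are supported in $\{y\in J'\}$, and that $f$ and $w$ involve only $|m|\le j+1$. Let $(h_0,A)$ solve \eqref{e:ode0} with $g=f_0$, and define the real function
\[
W=Ae^{i\xi^2t}+\overline Ae^{-i\xi^2t}.
\]
Since $\zeta=1$ on $\supp A$, the coefficient $m=0$ of $W(u+p)$ is $aA\sin(\xi x)$. We define $h_m$ for $m\ne0$ by the formulas of Step~2, so that
\[
(\partial_x^2+m\xi^2)h_m=-f_m+\big(W(u+p)\big)_m\qquad\text{for all }m .
\]
By \eqref{e:odem} and \eqref{e:ode0}, $|A|_j\le C[f]_j$ and $[h]_j\le C\mu\xi^{-1}[f]_j$. We replace $(w,V')$ by $(w+h,V'+W)$. The new residual is
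\[
f^{\rm new}=\cL h-W(w-p)-(V'+W)h .
\]
Summing over the steps already taken, $[w-p]_j\le Ca\mu^9/\xi$, and the two coefficients of $V'+W$ have norm at most $Ca\mu^8$. Moreover $[Wg]_j\le2a^{-1}|A|_j[g]_j$ for any $g$, and likewise for $V'+W$. Therefore
\[
[f^{\rm new}]_{j+1}\le C\mu^9\xi^{-1}[f]_j\le\tfrac13[f]_j
\]
for large $\mu$. The conditions on supports and on $m$ are preserved.

After the last step, $[f]_{\mu+1}\le C_1\mu^83^{-\mu}$. Finally $\|e^{-im\xi^2t}\|_{\mu^{22}}\le3$ for $|m|\le\mu+2$, and \eqref{e:goal} follows.
\end{proof}

\subsection{Construction of the solution}
\emph{The approximate solution.} Let $\psi=J_0(j_{0,1}r)$, which is positive in $\D$. Choose cutoffs with
\begin{align*}
\chi_1(\theta)&=1\text{ for }|\theta|\le\theta_1,\quad0\text{ for }|\theta|\ge\theta_2;&\chi_2(X)&=0\text{ for }X\le3s,\quad1\text{ for }X\ge4s;\\
\varphi_1(\theta)&=1\text{ for }|\theta|\le\theta_2,\quad0\text{ for }|\theta|\ge\theta_3;&\varphi_2(X)&=0\text{ for }X\le s,\quad1\text{ for }X\ge2s.
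\end{align*}
Put $\varphi=\varphi_1\varphi_2$. For a large integer $\Lambda$, define the time-independent functions
\[
u_0=(1-\chi_1\chi_2)\,\psi e^{-\Lambda\varphi},\qquad V_0=\frac{\Delta(\psi e^{-\Lambda\varphi})}{\psi e^{-\Lambda\varphi}}=-j_{0,1}^2-2\Lambda\,\partial_r\varphi\,\frac{\partial_r\psi}\psi+\Lambda^2|\nabla\varphi|^2-\Lambda\Delta\varphi .
\]
Since $\partial_r\varphi=0$ for $r\ge1/2$, the real function $V_0$ is Gevrey on $\overline\D$. The function $u_0$ vanishes on $\partial\D$ and on $\{X>c\}$. Let $\mu_0=\Lambda^3$. We have $\|e^{-\Lambda\varphi}\|_{\mu_0}\le\|e^{-\varphi}\|_{\mu_0}^\Lambda\le(1+C/\mu_0)^\Lambda\le2$, and so $\|u_0\|_{\mu_0},\|V_0\|_{\mu_0}\le\mu_0$.

On the support of $\chi_1\chi_2$ we have $\varphi=1$ and $\nabla\varphi=0$. Hence
\[
(P-V_0)u_0=-e^{-\Lambda}[\Delta,\chi_1\chi_2]\psi=R^1+R^2,
\]
where $R^1$ collects the terms in which $\chi_1$ is differentiated. Then $R^1$ is supported in $\Sigma_1\cap\{\theta_1\le|\theta|\le\theta_2\}$, $R^2$ is supported in $\Sigma_2\cap\{3s\le X\le4s\}$, and $\|R^i\|_{\mu_0}\le Ce^{-\Lambda}$.

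\emph{Removal of the errors.} Let $\Gamma$ be the union of the ends $\Sigma_1\cap\{r=s/2\}$ and $\Sigma_2\cap\{|Y|=1/2\}$. It is a compact subset of the interior $\Omega$ of $\{z\in\D:\varphi=0\}$. A smooth function on a strip which vanishes for $y$ near $\partial J$ extends by zero to a smooth function on $\overline\D\setminus\Gamma$. We now take norms over $[0,T]\times(\overline\D\setminus\Gamma)$.

Put $\mu_{k+1}=\mu_k^{45}$ and $\eps_k=\exp(-\mu_k^{1/45^2})$, so that $\eps_{k+2}=e^{-\mu_k}$. At stage $k\ge0$ we have $(P-V_k)u_k=R^1+R^2$. We apply Lemma~\ref{l:step}, with $\mu_k$ and $\eps_k$, to $R^1$ on $\Sigma_1$ if $k$ is even and to $R^2$ on $\Sigma_2$ if $k$ is odd. We set $u_{k+1}=u_k+w$ and $V_{k+1}=V_k+V'$. This replaces the treated error by $R'$ and leaves the other one unchanged.

If $\Lambda$ is large, the hypotheses of the lemma hold at every stage. Indeed, the error treated at stage $k\ge2$ was produced at stage $k-2$, and $Ce^{-\Lambda}\le\eps_1\le\eps_0$. The increments have $\|\cdot\|_{\mu_{k+1}}$-norm at most $\mu_{k+1}\sqrt{\eps_k}$, which is $O(\mu_k^{-N})$ for every $N$. The supports in $y$ grow by at most $\sum1/\mu_k$, so they stay away from $\partial J$.

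Thus $(u_k,V_k)$ converges in every $C^N$ norm to a pair $(u_\infty,V_\infty)$, with $V_\infty$ real and $(P-V_\infty)u_\infty=0$ on $[0,T]\times(\overline\D\setminus\Gamma)$. The function $u_\infty$ vanishes on $\partial\D$ and on $\{X>c\}$. Moreover $u_\infty-u_0\to0$ in every $C^N$ norm as $\Lambda\to\infty$.

\emph{The ends of the strips.} Fix compact neighbourhoods $K\Subset K'$ of $\Gamma$ in $\Omega$. Let $\eta$ be a cutoff equal to $0$ near $\Gamma$ and to $1$ outside $K$, and put $v=u_0+\eta(u_\infty-u_0)$. This function is smooth on $[0,T]\times\overline\D$. On $K'$ it tends to $\psi>0$ in every $C^N$ norm as $\Lambda\to\infty$. For large $\Lambda$ we may therefore define a smooth potential $\tilde V$ by $\tilde V=Pv/v$ on $K'$ and $\tilde V=V_\infty$ outside $K$. Then $Pv=\tilde Vv$, and $\operatorname{Im}\tilde V$ is supported in $[0,T]\times K$.

It remains to remove this imaginary part. Let $b$ be the real solution of
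\[
\partial_tb+2\operatorname{Im}(\nabla v/v)\cdot\nabla b=-\operatorname{Im}\tilde V,\qquad b|_{t=0}=0 .
\]
The velocity field tends to zero on $K'$ as $\Lambda\to\infty$. For large $\Lambda$, the characteristics which meet $K$ stay in a compact subset of the interior of $K'$ during $[0,T]$. So $b$ is smooth and supported there, and we extend it by zero. The function $u=e^bv$ solves $Pu=Vu$ with
\[
V=\tilde V+i\partial_tb+2\nabla b\cdot\nabla v/v+\Delta b+|\nabla b|^2 .
\]
This potential is smooth, and it is real by the equation for $b$. The solution $u$ vanishes on $\partial\D$ and on $\{X>c\}$, and has no zero in $K'$. \qed

\appendix
\section{Uniform asymptotics of Bessel functions}\label{s:bessel}

We prove Lemma~\ref{l:bessel} by the Liouville--Green method. We use the following facts from \cite{Wat}. For fixed $n$, $J_n(x)=\sqrt{2/(\pi x)}\,(\cos(x-\frac{n\pi}2-\frac\pi4)+o(1))$ as $x\to\infty$, and $j_{n,k}=(k+\frac n2-\frac14)\pi+o(1)$ as $k\to\infty$. Uniformly in $n$, $j_{n,1}-n\asymp(1+n)^{1/3}$. If $J_n(\lambda)=0$, then $\int_0^1J_n(\lambda r)^2r\,dr=J_n'(\lambda)^2/2$.

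(i) The formula $J_n(x)=\frac1\pi\int_0^\pi\cos(nt-x\sin t)\,dt$ gives $|J_n|,|J_n'|\le1$. For $x<n$, the derivative of the phase is monotone and at least $n-x$, so $|J_n(x)|\lesssim(n-x)^{-1}$. The uniform bound $|J_n(x)|\le x^{-1/3}$ is in \cite{Lan}.

(ii) As a function of $S$, $Y=\sqrt{\pi w/2}\,J_n(x)$ solves
\[
Y''+(1+Q)Y=0,\qquad Q=\frac{(w^2+n^2)(w^2+5n^2)}{4w^6}.
\]
The function $Q$ is positive, decreasing and $O(S^{-2})$. Put $Y=\varrho\sin\phi$ and $Y'=\varrho\cos\phi$. Then
\[
\phi'=1+Q\sin^2\phi,\qquad\varrho'/\varrho=-Q\sin\phi\cos\phi .
\]
So $\varrho$ and $\phi-S$ have limits at infinity. By the asymptotics for fixed $n$ these limits are $1$ and $\pi/4$, for a suitable determination of $\phi$, and $\phi(j_{n,k})=k\pi$. Integrating from infinity gives the bounds on $\varrho$, and
\[
\phi=S+\frac\pi4-\frac12\int_S^\infty Q+\frac12\int_S^\infty Q\cos2\phi .
\]
Since $dS=w^2x^{-2}dw$, we have $\frac12\int_S^\infty Q=\frac1{8w}+\frac{5n^2}{24w^3}$. The last integral is $O(S^{-2})$: write $\cos2\phi=\phi'\cos2\phi+O(Q)$ and integrate by parts.

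(iii) The bound on $j_{n,1}$ shows that $S\gtrsim1$ at all zeros. So (ii) applies there, and $k_a\asymp S\asymp\lambda_a\beta_a^3$. At a zero, $|J_n'|=\varrho\sqrt{2w/\pi}/x$, which gives the normalization.

(iv) The first assertion follows from $\phi'\asymp1$ and $\partial_xS\le1$. The second is the min--max principle for the operators $-\partial_r^2-r^{-1}\partial_r+n^2r^{-2}$ on $(0,1)$. \qed

\end{document}
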